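# Bieberbach groups of dimension n are generated by n elements

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the conjecture of Dekimpe and Penninckx that the fundamental group of a closed flat $n$-manifold is generated by $n$ elements. More generally, a finitely generated virtually soluble group of finite Hirsch length $h$ is generated by a finite subgroup together with $h$ elements. The proof is an induction over the singular fibres of orbifold fibrations. By a separate argument we settle the 2-adic analogue, a question of Klopsch: a torsion-free compact 2-adic Lie group has rank equal to its dimension.

## 1. Introduction

Write $d(\Gamma)$ for the minimal number of generators of a group $\Gamma$. A *Bieberbach group* of dimension $n$ is a torsion-free $n$-dimensional crystallographic group, that is, the fundamental group of a closed flat $n$-manifold.

**Conjecture (Dekimpe–Penninckx [DP]).** Every Bieberbach group $\Gamma$ of dimension $n$ satisfies $d(\Gamma)\le n$.

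### Previous results

The conjecture was known in the following cases:

- the holonomy group is elementary abelian (Dekimpe–Penninckx [DP]);
- it is a $p$-group with $p$ odd (Adem–Dekimpe–Petrosyan–Putrycz [ADPP]);
- it is 2-generated, or has order prime to 6 (Chung [Ch]);
- $n\le 6$, by computer (see [Ch]).

The best general bound I know of is $d(\Gamma)\le 2n$, proved in [ADPP] for holonomy a 2-group and in [Ch] for arbitrary holonomy.

### New results

The Hirsch length $h(\Gamma)$ of a virtually soluble group is the sum of the torsion-free ranks of the derived factors of a soluble subgroup of finite index. It is additive in extensions and does not increase on passing to subgroups.

**Theorem A.** *Let $\Gamma$ be a finitely generated virtually soluble group of finite Hirsch length $h$. Then there are a finite subgroup $F\le\Gamma$ and elements $x_1,\dots,x_h$ with $\Gamma=\langle F,x_1,\dots,x_h\rangle$.*

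**Corollary.**

1. *If $\Gamma$ is also torsion-free, then $d(\Gamma)\le h(\Gamma)$. In particular, the Dekimpe–Penninckx conjecture is true.*
2. *Let $M$ be a closed aspherical $n$-manifold with virtually polycyclic fundamental group, for example a flat, almost flat or infra-solv manifold. Then $\pi_1M$ is generated by $n$ elements, and so is every finite group acting freely on $M$.*

Part 1 is immediate. For part 2, if a finite group $S$ acts freely on $M$, then $\pi_1(M/S)$ is torsion-free, virtually polycyclic of Hirsch length $n$, and maps onto $S$. The torus shows that all these bounds are sharp.

There is a parallel problem for $p$-adic groups. The *rank* of a profinite group is the supremum of the numbers of topological generators of its closed subgroups. Klopsch [Kl, Question 1.1] asked whether rank equals dimension for every torsion-free compact $p$-adic Lie group. He proved this for odd $p$ and left $p=2$ open.

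**Theorem B.** *Every 2-adic analytic pro-2 group $G$ has a finite subgroup $F$ with $d(G)\le\dim G+d(F)$. Every torsion-free compact 2-adic Lie group has rank equal to its dimension.*

Theorem B is proved in Section 7, which is independent of Sections 2–6.

### The method

We start from the viewpoint of Ratcliffe and Tschantz [RT1, RT2]. A geometric fibration of a flat orbifold $E^n/\Gamma$ corresponds to an extension
$$1\to N\to\Gamma\to\Delta\to1$$
with $\Delta$ crystallographic. In [RT2] the base is a circle or an interval, and the total space is recovered from the generic fibre and the action of generators of $\Delta$ on it. Over an interval, these generators are the reflections belonging to the two singular fibres.

For such a fibration, $\Gamma$ is generated by the group of one fibre and one more element, provided that over an interval we choose a *singular* fibre. A one-dimensional base need not exist, but a base with rationally irreducible holonomy always does. We show that over such a base of dimension $m$, the group $\Gamma$ is generated by the group of one well-chosen fibre and $m$ more elements. Induction on dimension then gives Theorem A.

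## 2. Notation and quoted results

A crystallographic group $\Delta$ of dimension $n$ has translation lattice $L\cong\mathbb Z^n$ and finite point group $G=\Delta/L\le GL(L)$. Conversely, by Zassenhaus's theorem, any extension of a lattice by a finite group acting faithfully is crystallographic. We write $t_l$ for translation by $l\in L$.

We call $\Delta$ *irreducible* if $L_{\mathbb Q}=L\otimes\mathbb Q$ is a simple $\mathbb QG$-module. In that case, a normal subgroup of $G$ that fixes a nonzero vector is trivial.

For $Y\le X$ and an $\mathbb F_pX$-module $V$, let $z(X,Y;V)$ be the dimension of the space of 1-cocycles $X\to V$ that vanish on $Y$. Put $z(X;V)=z(X,1;V)$. Dimensions of modules in characteristic $p$ are taken over $\mathbb F_p$. A cocycle is determined by its values on generators, so $z(X;V)\le d(X)\dim V$.

Besides textbook material, we use four results.

**(R1)** (Minkowski.) A finite subgroup of $GL_n(\mathbb Z)$ acts faithfully modulo every odd prime. An element of finite order that is trivial modulo 2 has order at most 2.

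**(R2)** ([HR, Theorem 1.2]; see also [Tr, Theorem 1.5].) A completely reducible subgroup of $GL_n(\mathbb F_3)$ is generated by $n$ elements.

**(R3)** ([ADPP, Proposition 2.2]; see also [Kl, §3].) For $p$ odd, a finite $p$-subgroup $P$ of $GL_m(\mathbb Q)$ satisfies $d(P)\le m/(p-1)$.

**(R4)** (Aschbacher–Guralnick [AG].) If $V$ is a faithful simple $\mathbb F_pS$-module for a finite group $S$, then $|H^1(S,V)|<|V|$.

The classification of finite simple groups enters only through (R2) and (R4).

## 3. Three lemmas

The first lemma provides the base of the fibration.

**Lemma 1.** *Let $\Gamma$ be finitely generated, and let $\Gamma_0$ be a normal subgroup of finite index with infinite abelianization. Then $\Gamma$ maps onto an irreducible crystallographic group of positive dimension whose point group is a quotient of $\Gamma/\Gamma_0$.*

*Proof.* Choose a simple quotient $W$ of the $\mathbb Q[\Gamma/\Gamma_0]$-module $\Gamma_0^{\rm ab}\otimes\mathbb Q$. The kernel of $\Gamma_0\to W$ is normal in $\Gamma$. After factoring it out, we may assume that $\Gamma_0$ is a lattice in $W$.

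The centre of $C=C_\Gamma(\Gamma_0)$ has finite index in $C$, so $[C,C]$ is finite by Schur's theorem. Hence the torsion elements of $C$ form a finite characteristic subgroup $T$, and $C/T$ is a lattice containing $\Gamma_0$ with finite index. The group $\Gamma/C$ acts faithfully on $C/T$, and $(C/T)\otimes\mathbb Q\cong W$. So $\Gamma/T$ is the required quotient. ∎

The second lemma is a relative form of Gaschütz's counting argument [Ga].

**Lemma 2.** *Let $Y\le X$, and let $N$ be a finite soluble normal subgroup of $X$. Suppose that $X=\langle Y,x_1,\dots,x_k\rangle N$ and that*
$$z(X,Y;V)\le k\dim V$$
*for every chief factor $V$ of $X$ inside $N$. Then $X=\langle Y,y_1x_1,\dots,y_kx_k\rangle$ for some $y_i\in N$.*

*Proof.* We use induction on $|N|$, the case $N=1$ being trivial. Let $V\le N$ be a minimal normal subgroup of $X$. Inflation of cocycles is injective, so the hypotheses pass to $X/V$. We may therefore assume that $X=\langle Y,x_1,\dots,x_k\rangle V$.

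For $a\in V^k$ put $H_a=\langle Y,a_1x_1,\dots,a_kx_k\rangle$. Since $H_aV=X$ and $V$ is abelian, $H_a\cap V$ is normal in $X$. So either $H_a=X$ or $H_a$ is a complement to $V$.

Suppose that all the $H_a$ are complements. They are pairwise distinct, because a complement contains exactly one element of each coset $Vx_i$. The map $vh\mapsto v$ (for $v\in V$, $h\in H_a$) is a nonzero cocycle whose zero set is exactly $H_a$. This gives $|V|^k$ distinct nonzero cocycles vanishing on $Y$, contrary to the hypothesis. ∎

The third lemma is known (compare [HR]). We deduce it from the results quoted above.

**Lemma 3.** *Every finite subgroup $G$ of $GL_n(\mathbb Q)$ satisfies $d(G)\le n$.*

*Proof.* We may assume $n\ge2$. The group $G$ preserves a lattice, so it embeds in $GL_n(\mathbb F_3)$ by (R1). Let $N$ be the kernel of its action on the direct sum of the composition factors of $\mathbb F_3^n$. Then $N$ is a 3-group, and $d(G/N)\le n$ by (R2).

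Let $P$ be a Sylow 3-subgroup of $G$ and $V$ a simple $\mathbb F_3G$-module. Restriction $H^1(G,V)\to H^1(P,V)$ is injective, so (R3) gives
$$z(G;V)\le \dim V+\dim H^1(P,V)\le(1+n/2)\dim V\le n\dim V.$$
Apply Lemma 2 with $Y=1$ and $k=n$. ∎

## 4. Choosing the fibre: the prime 2

The choice of finite subgroup is dictated by homomorphisms to $\mathbb Z/2$. Over an irreducible base whose point group is a nontrivial 2-group, the right fibre lies over the centre of a point reflection.

**Proposition 4.** *Let $\Gamma$ be finitely generated and virtually abelian, with $h(\Gamma)=n$. Let $\varphi$ be a homomorphism from $\Gamma$ to an elementary abelian 2-group. Then some finite subgroup $F\le\Gamma$ satisfies $[\varphi(\Gamma):\varphi(F)]\le2^n$.*

*Proof.* We use induction on $n$. If $n=0$, take $F=\Gamma$.

Let $n>0$, and let $A\cong\mathbb Z^n$ be normal of finite index. Passing to a subgroup of odd index does not change the image of $\varphi$. So we may assume that $\Gamma/A$ is a 2-group. Lemma 1 gives a surjection $\pi:\Gamma\to\Delta$, where $\Delta$ is irreducible of dimension $m\ge1$, with lattice $L$ and point group a 2-group $G$. Let
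$$\psi:\Delta\to\varphi(\Gamma)/\varphi(\ker\pi)$$
be the induced surjection.

*Claim: some finite $F_1\le\Delta$ satisfies $[\psi(\Delta):\psi(F_1)]\le2^m$.*

If $G=1$, then $\Delta=\mathbb Z$ and we take $F_1=1$. Otherwise $G$ has a central involution, which acts as $-1$ by irreducibility. Let $s\in\Delta$ be a lift of it, and put $F_1=C_\Delta(s)$. Since $t_lst_l^{-1}=t_{2l}s$, we have $F_1\cap L=0$. Thus $F_1$ is finite.

Define $c:\Delta\to L$ by $\gamma s\gamma^{-1}=t_{c(\gamma)}s$. Then
$$c(t_l\gamma)=2l+c(\gamma),\qquad c(\gamma)=c(\gamma')\iff\gamma F_1=\gamma'F_1 .$$
So $c$ induces an injection of the coset space $\Delta/LF_1$ into $L/2L$.

Put $L_0=L\cap\ker\psi$, which contains $2L$. Each $t_{c(\gamma)}$ is a commutator, so $c$ takes values in $L_0$. Therefore
$$[\psi(\Delta):\psi(F_1)]\le[\Delta:LF_1]\cdot|\psi(L)|\le[L_0:2L]\,[L:L_0]=2^m .$$
This proves the claim.

The group $\Gamma_1=\pi^{-1}(F_1)$ is finitely generated and virtually abelian. It has Hirsch length $n-m$, and $[\varphi(\Gamma):\varphi(\Gamma_1)]\le2^m$. Apply the induction hypothesis to $\Gamma_1$. ∎

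Take $\varphi$ to be the map onto the largest elementary abelian 2-quotient of $\Gamma$. We obtain a finite subgroup $F$ with
$$z(\Gamma,F;\mathbb F_2)\le n. \tag{1}$$

## 5. The other simple modules

**Proposition 5.** *Let $\Delta$ be irreducible of dimension $n\ge3$, with lattice $L$ and point group $G$. Let $p$ be a prime and $V$ a simple $\mathbb F_pG$-module, other than the trivial module $\mathbb F_2$. Then $z(\Delta;V)\le n\dim V$.*

*Proof.* Put $v=\dim V$ and $e=\dim\operatorname{End}_G(V)$, so that $e$ divides $v$. Let $C$ be the kernel of the action of $G$ on $V$, and put $\bar C=C/[C,C]C^p$. Define integers $a,b$ by
$$\dim\operatorname{Hom}_G(\bar C,V)=ae,\qquad \dim\operatorname{Hom}_G(L,V)=be .$$
Then $V^a$ is a quotient of $\bar C$, and $V^b$ is a quotient of $L/pL$. Lemma 3 gives $\dim\bar C\le n$, so
$$av\le n,\qquad bv\le n. \tag{2}$$

The restriction of a cocycle to a normal subgroup that acts trivially is an equivariant homomorphism. Applying this to $L\trianglelefteq\Delta$ and then to $C\trianglelefteq G$ gives
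$$z(\Delta;V)\le z(G/C;V)+(a+b)e. \tag{3}$$

**Case 1: $e<v$.** Then $e\le v/2$, so $(a+b)e\le n$ by (2). By (R4), $z(G/C;V)\le2v-1$. Since $(n-2)(v-1)\ge1$, we get
$$z(\Delta;V)\le 2v-1+n\le nv.$$

In the remaining cases $e=v$. Then $G/C$ embeds in the multiplicative group of the field $\operatorname{End}_G(V)$, so it is cyclic of order prime to $p$. Hence $z(G/C;V)\le v$. By (3) it suffices to show that $a+b<n$. **Suppose that $a+b\ge n$.**

**Case 2: $e=v\ge2$.** By (2), $v=2$ and $a=b=n/2$. So both $\bar C$ and $L/pL$ are isomorphic to $V^{n/2}$. In particular, $C$ is nontrivial and acts trivially on $L/pL$.

By (R1), $p=2$ and $C=\bar C$ is elementary abelian of order $2^n$. Such a group is diagonalizable over $\mathbb Q$, so it is a full group of diagonal sign matrices and contains $-1$. Thus $G$ fixes a nontrivial element of $C\cong V^{n/2}$. This is impossible, as $V$ is simple and nontrivial.

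**Case 3: $v=1$ and $p$ is odd.** Let $P$ be a Sylow $p$-subgroup of $C$, and put $n_0=\dim_{\mathbb Q}L_{\mathbb Q}^P$. The group $P$ maps onto $\bar C$ and acts faithfully on $L_{\mathbb Q}/L_{\mathbb Q}^P$. By (R3),
$$a\le d(P)\le\frac{n-n_0}{p-1}. \tag{4}$$
In particular $b>0$.

Filter $L$ by $P$-sublattices whose successive quotients $L_i$ are torsion-free and rationally simple. Exactly $n_0$ of the $L_i$ are trivial of rank one.

Consider a nontrivial $L_i$, of rank $n_i$. Choose a central element $\zeta$ of order $p$ in the image of $P$ in $GL(L_i)$. It fixes no nonzero vector, so
$$[L_i:(1-\zeta)L_i]=p^{n_i/(p-1)}.$$
Hence $\dim\operatorname{Hom}_P(L_i,\mathbb F_p)\le n_i/(p-1)$, with equality only if $P$ acts trivially on $L_i/(1-\zeta)L_i$. Summing over $i$ gives
$$b\le n_0+\frac{n-n_0}{p-1}. \tag{5}$$

Since $a+b\ge n$, equality holds throughout (4) and (5), and either $P=1$ or $p=3$.

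Suppose that $P\ne1$. Equality in (5) shows that each $g\in P$ acts on each nontrivial $L_i$ as $1+(1-\zeta)X_g$, where $X_g\in\operatorname{End}(L_i)$ commutes with $\zeta$. Since $(1-\zeta)^2=-3\zeta$, these operators commute modulo 3, and their cubes are trivial modulo 3. By (R1), the image of $P$ in $GL(L_i)$ is elementary abelian. By Maschke's theorem $P$ acts faithfully on $\bigoplus L_i$, so $P$ is elementary abelian.

Thus, whether or not $P$ is trivial, $|P|=p^a$. The kernel $K$ of the surjection $C\to V^a$ is therefore a normal subgroup of $G$ of order prime to $p$. Since $b>0$, the module $V$ is a quotient of $L$. The operator $\sum_{k\in K}k$ acts on $V$ as $|K|\neq0$, so it is nonzero on $L$. Hence $K$ fixes a nonzero vector, and $K=1$.

It follows that $C=P\cong V^a$ as a $G$-module. As $\dim V=1$, every subgroup of $C$ is normal in $G$. There are two possibilities.

- *$C\ne1$.* Then $p=3$, and $n_0=0$ by irreducibility. The kernel of $C$ on a simple $\mathbb QC$-submodule of $L_{\mathbb Q}$ has index 3 in $C$. It is normal in $G$ and fixes a nonzero vector, so it is trivial. Hence $a=1$, and equality in (4) gives $n=2$.
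- *$C=1$.* Then $b=n$, and $G$ is cyclic of order $r$ prime to $p$ and acts on $L/pL$ by scalars. By irreducibility, the characteristic polynomial of a generator is the $r$-th cyclotomic polynomial. This has no repeated root modulo $p$, so $n=1$.

Both contradict $n\ge3$. ∎

## 6. Proof of Theorem A

**Proposition 6.** *An irreducible crystallographic group $\Delta$ of dimension $n$ is generated by a finite subgroup and $n$ elements.*

*Proof.* If $n=1$, then $\Delta$ is infinite cyclic or infinite dihedral, and the statement is clear.

Let $n=2$. A group of exponent at most 2 is diagonalizable over $\mathbb Q$, so the rotation subgroup of $G$ is generated by an element $\rho$ of order 3, 4 or 6. A lift $\tilde\rho\in\Delta$ is a rotation of finite order. The ring $\mathbb Z[\rho]$ is a principal ideal domain, so $L$ is generated over it by one vector $l$. The subgroup $\langle\tilde\rho,t_l\rangle$ has index at most 2 in $\Delta$. So $F=\langle\tilde\rho\rangle$ and two further elements suffice.

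Now let $n\ge3$. Choose a finite $F\le\Delta$ satisfying (1). Put $r=|G|$ and $M=rL$.

**Step 1: generation modulo $M$.** By Lemma 3, $G$ has generators $g_1,\dots,g_n$, and we may take $g_1\ne1$. Apply Lemma 2 to $X=\Delta/M$, $N=L/M$ and the image of $F$, with $k=n$. The hypothesis on cocycles holds by (1) and Proposition 5. We obtain lifts $x_i$ of the $g_i$ with
$$\Delta=\langle F,x_1,\dots,x_n\rangle M. \tag{6}$$
Multiplying the $x_i$ by elements of $M$ preserves (6).

**Step 2: we may assume that $Y=\langle F,x_1,\dots,x_{n-1}\rangle$ is infinite.** This is clear if $x_1$ has infinite order. Otherwise the fixed set $A$ of $x_1$ is a proper affine subspace of $\mathbb R^n$. So is $\{u-x_2u:u\in A\}$, and we can choose $l\in M$ outside it. Then $x_1$ and $t_lx_2$ have no common fixed point, so they generate an infinite group. Replace $x_2$ by $t_lx_2$. Since $n\ge3$, the group $Y$ is now infinite.

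Thus $Y$ contains a nonzero translation. By irreducibility, the $G$-submodule $L'$ generated by this translation has finite index in $L$. Let $q$ be the product of the primes that divide $[L:L']$ but not $r$.

**Step 3: if $p\nmid r$ and $V$ is a simple $\mathbb F_pG$-module, then $z(\Delta,Y;V)\le\dim V$.** Let $G_0\ne1$ be the image of $Y$ in $G$. A cocycle vanishing on both $Y$ and $L$ comes from $G$. Since $H^1(G,V)=0$, it is the coboundary of a vector in $V^{G_0}$. Hence
$$z(\Delta,Y;V)\le\dim\operatorname{Hom}_G(L,V)+\dim V^{G_0}=\dim\operatorname{Hom}_G\big(L\oplus\mathbb Z[G/G_0],V\big). \tag{7}$$

Let $\varepsilon=|G_0|^{-1}\sum_{g\in G_0}g$. Then
$$\mathbb QG=\mathbb QG\varepsilon\oplus\mathbb QG(1-\varepsilon),\qquad \mathbb QG\varepsilon\cong\mathbb Q[G/G_0].$$
As $G_0\neq 1$ acts faithfully, $(1-\varepsilon)L_{\mathbb Q}\ne0$. So the simple module $L_{\mathbb Q}$ occurs in $\mathbb QG(1-\varepsilon)$. Therefore $L_{\mathbb Q}\oplus\mathbb Q[G/G_0]$ is isomorphic to a direct summand of $\mathbb QG$.

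By the theorems of Brauer–Nesbitt and Maschke, the reduction of $L\oplus\mathbb Z[G/G_0]$ modulo $p$ is isomorphic to a direct summand of $\mathbb F_pG$. So the right side of (7) is at most $\dim\operatorname{Hom}_G(\mathbb F_pG,V)=\dim V$.

**Step 4: conclusion.** By (6) and Step 3, Lemma 2 applies to $X=\Delta/qM$, $N=M/qM$ and the image of $Y$, with $k=1$. It gives $x_n'\in Mx_n$ such that $H=\langle Y,x_n'\rangle$ maps onto $\Delta/qrL$.

In particular $H$ maps onto $G$. So $H\cap L$ is a $G$-submodule, and it contains $L'$. Thus $B=L/(H\cap L)$ is finite, and every prime dividing $|B|$ divides $qr$. But $(H\cap L)+qrL=L$, so $qrB=B$. Hence $B=0$ and $H=\Delta$. ∎

**Proof of Theorem A.** We use induction on $h$. If $\Gamma$ is finite, take $F=\Gamma$.

Otherwise choose a soluble normal subgroup of finite index, and let $\Gamma_0$ be the last term of its derived series that has finite index. Then $\Gamma_0$ is normal in $\Gamma$ and has infinite abelianization. Lemma 1 gives a surjection $\pi:\Gamma\to\Delta$ onto an irreducible crystallographic group of dimension $m\ge1$.

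By Proposition 6 there are a finite $F_1\le\Delta$ and $x_1,\dots,x_m\in\Gamma$ with
$$\Gamma=\langle\pi^{-1}(F_1),x_1,\dots,x_m\rangle .$$
Since $\Gamma$ is finitely generated, we may replace $\pi^{-1}(F_1)$ here by a finitely generated subgroup $\Gamma_1$ of it. Then
$$h(\Gamma_1)\le h(\ker\pi)=h-m.$$
By induction, $\Gamma_1$ is generated by a finite subgroup and at most $h-m$ elements. ∎

## 7. The 2-adic analogue

A finite group $H$ is *$d$-maximal* if $d(K)<d(H)$ for every proper subgroup $K$. For odd $p$, the $d$-maximal $p$-groups have class at most 2 (see [GK]). This fails for $p=2$.

It was conjectured in [AZG, Conjecture 5.2] that the class of a $d$-maximal 2-group is bounded in terms of its number of generators. We prove this conjecture and deduce Theorem B.

**Theorem 7.** *Let $H$ be a $d$-maximal finite 2-group with $d(H)=d\ge1$. Then $H$ has class at most $d$ and order at most $2^{d(d+1)/2}$.*

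*Proof.* Put $P_1=H$, $P_{i+1}=P_i^2[P_i,H]$, $V_i=P_i/P_{i+1}$ and $n_i=\dim V_i$. Thus $P_2$ is the Frattini subgroup $\Phi(H)$, and $n_1=d$. We have $[P_i,P_j]\le P_{i+j}$, so commutators make $\bigoplus V_i$ a graded Lie algebra over $\mathbb F_2$.

Squaring induces linear maps $\pi:V_i\to V_{i+1}$ for $i\ge2$. It also induces a quadratic map $Q:V_1\to V_2$ with
$$Q(x+y)=Q(x)+Q(y)+[x,y].$$
The values of $Q$ span $V_2$, because $\Phi(H)$ is generated by squares. The group identity $[x^2,y]=[x,y]\,[[x,y],x]\,[x,y]$ gives
$$[Q(x),y]=\pi[x,y]+[[x,y],x],\qquad[\pi w,y]=\pi[w,y] \tag{8}$$
for $x,y\in V_1$ and $w\in V_i$, $i\ge2$.

**Step 1: $\pi:V_i\to V_{i+1}$ is onto for every $i\ge2$.** This step adapts the classical centralizer argument for odd primes (compare [GK]).

Suppose that $\pi V_2\ne V_3$. Choose $N$ with $P_2^2P_4\le N<P_3$ and $[P_3:N]=2$. Then $N$ is normal, and $H/N$ is $d$-maximal since $N\le\Phi(H)$. We work in $H/N$, where $P_2$ is elementary abelian and $P_3=[P_2,H]$ is central of order 2.

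Put $C=C_H(P_2)$ and $Z=P_2\cap Z(H)$. The commutator pairing $H/P_2\times P_2\to P_3$ is bilinear and nonzero, so $[H:C]=[P_2:Z]>1$. For each $h\in H$, the map $c\mapsto[c,h]$ is a homomorphism $C\to P_2$, and so it kills $\Phi(C)$. Hence $\Phi(C)\le Z$, and
$$2^{d(C)}\ge[C:Z]=[H:P_2]=2^d.$$
This contradicts $d$-maximality. So $\pi V_2=V_3$.

If $i\ge3$ and $V_i=\pi V_{i-1}$, then (8) gives $[V_i,V_1]\subseteq\pi V_i$. Hence $V_{i+1}=\pi V_i+[V_i,V_1]=\pi V_i$.

**Step 2: if $k\ge2$ and $n_k>0$, then $n_{k+1}<n_k$.** This step uses Serre's argument on ideals stable under Steenrod operations [Se]. Identity (9) below is a form of the "Bockstein closed" condition of [PY].

Suppose the assertion fails. By Step 1, $\pi:V_k\to V_{k+1}$ is then bijective.

Let $\Bbbk$ be an algebraic closure of $\mathbb F_2$. Extend $\pi$ linearly and the bracket bilinearly over $\Bbbk$. Fix a basis $e_1,\dots,e_d$ of $V_1$. For $x=\sum\xi_ie_i\in V_1\otimes\Bbbk$, put
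$$Q(x)=\sum_i\xi_i^2Q(e_i)+\sum_{i<j}\xi_i\xi_j[e_i,e_j],\qquad\sigma x=\sum_i\xi_i^2e_i .$$
Then
$$[Q(x),x]=\pi[x,\sigma x]. \tag{9}$$
To see this, compare coefficients. On the left, the coefficient of $\xi_i^3$ is $[Q(e_i),e_i]=0$. For $i\neq j$, that of $\xi_i^2\xi_j$ is $[Q(e_i),e_j]+[[e_i,e_j],e_i]$, which equals $\pi[e_i,e_j]$ by (8). For distinct $i,j,l$, that of $\xi_i\xi_j\xi_l$ vanishes by the Jacobi identity.

Put $q=\pi^{k-2}Q$, with polarization $\beta(x,y)=\pi^{k-2}[x,y]$. Let $X\subseteq V_1\otimes\Bbbk$ be the zero set of $q$. It contains $0$ and is defined by $n_k$ equations over $\mathbb F_2$. So $\sigma X=X$ and $\dim X\ge d-n_k$.

By (8) and (9), $\pi\beta(x,\sigma x)=[q(x),x]$. Since $\pi$ is injective on $V_k\otimes\Bbbk$, every $x\in X$ satisfies $\beta(x,\sigma x)=0$. Hence also $x+\sigma x\in X$.

We claim that $\beta(x,\sigma^jx)=0$ for all $x\in X$ and $j\ge0$. This holds for $j=0,1$. Suppose it holds up to some $j\ge1$, and apply it to $y=x+\sigma x$:
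$$0=\beta(y,\sigma^jy)=\beta(x,\sigma^jx)+\beta(x,\sigma^{j+1}x)+\beta(\sigma x,\sigma^{j}x)+\beta(\sigma x,\sigma^{j+1}x).$$
The first, third and fourth terms vanish by the hypothesis for $x$ and $\sigma x$. So the second vanishes too, and the claim follows.

Thus for $x\in X$, the span of all the $\sigma^jx$ lies in $X$. This span is $\sigma$-stable, so by Galois descent it equals $W\otimes\Bbbk$ for some subspace $W\le V_1$. Hence $X$ is a finite union of such subspaces. One of them satisfies
$$q(W)=0,\qquad \dim W\ge d-n_k.$$
Moreover $W\ne V_1$, since $q(V_1)$ spans $V_k\ne0$.

Let $K<H$ be the preimage of $W$. Let $R\trianglelefteq H$ be the preimage in $P_2$ of the kernel of $\pi^{k-2}:V_2\to V_k$. Every element of $K$ has its square in $R$. So $K/R$ is elementary abelian of rank $\dim W+n_k\ge d$. This contradicts $d$-maximality.

**Step 3: conclusion.** We have $n_2\le d(P_2)\le d-1$. By Step 2, the sequence $n_2,n_3,\dots$ decreases strictly until it reaches 0. Hence $P_{d+1}=1$ and
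$$\log_2|H|\le d+(d-1)+\dots+1. \qquad ∎$$

**Proof of Theorem B.** We use two standard facts from [DDMS]. First, $G$ has a uniform open normal subgroup $U$, whose rank is $\dim G$. Second, the open normal subgroups $U_k=U^{2^k}$ form a base of neighbourhoods of 1.

Put $d=d(G)$. We may assume $d\ge1$. For all large $k$ we have $d(G/U_k)=d$. Choose $H_k\le G/U_k$ minimal subject to $d(H_k)\ge d$. Its proper subgroups are generated by $d-1$ elements. So $H_k$ is $d$-maximal, and adjoining one element to a maximal subgroup shows that $d(H_k)=d$.

By Theorem 7, the orders $|H_k|$ are bounded. Hence there are a finite group $H$ with $d(H)=d$ and a homomorphism $\rho:H\to G/U$ that lifts to an embedding $H\to G/U_k$ for infinitely many $k$. The kernel of $\rho$ embeds in $U/U_k$, so $d(\ker\rho)\le\dim G$.

For each $k$, consider the set of maps $H\to G$ that lift $\rho$ and are homomorphisms modulo $U_k$. These sets are nonempty, compact and nested. A point of their intersection is a homomorphism $H\to G$ lifting $\rho$. Its image $F$ is finite and maps onto $\rho(H)$. Therefore
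$$d(G)=d(H)\le d(\ker\rho)+d(\rho(H))\le\dim G+d(F).$$

Finally, let $G$ be a torsion-free compact 2-adic Lie group. Its Sylow subgroups for odd primes are finite, hence trivial, so $G$ is pro-2. Every closed subgroup $K$ is torsion-free and analytic, so $d(K)\le\dim K\le\dim G$. A uniform open subgroup attains this bound. ∎
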